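\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\allowdisplaybreaks
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\J}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Er}{\mathcal E_{\rm r}}
\newcommand{\Enr}{\mathcal E_{\rm nr}}
\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Assu}[Thm]{Assumption}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\begin{flushleft}
{\Large\bf Failure of the Glassey conjecture for non-radial data in nine and more space dimensions}
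\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the wave equation $\Box u=|\partial_tu|^p$ in $n$ space dimensions with small, smooth and compactly supported data. The Glassey conjecture predicts global existence for $p>1+2/(n-1)$. This is known for $n=2,3$. Hidano, Wang and Yokoyama proved it for radial data in higher dimensions when $p<1+2/(n-2)$. We show that the conjecture is false for every $n\geq9$. For $n=10$ and $n\geq12$, it fails in the whole range covered by the radial theorem. We split the nonlinearity along a free wave into a resonant and a non-resonant part. For suitable data, the resonant part is a one-sided singular wave with a flat front, which blows up before it disperses.
\end{abstract}

\section{Introduction}
The subject of this paper is the semilinear wave equation
\begin{equation}\label{NLW}\tag{NLW}
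\Box u=F(\partial_tu),\qquad (u,\partial_tu)|_{t=0}=(\ep u_0,\ep u_1),
\end{equation}
where $(t,x)\in[0,\infty)\times\R^n$, $\Box=\partial_t^2-\Delta$, and $u$ is real-valued. The nonlinearity is $F(z)=|z|^p$ with $p>1$, and $u_0,u_1\in C_0^\infty(\R^n)$. We ask whether \eqref{NLW} has a global solution when $\ep>0$ is small.

Free waves decay like $t^{-(n-1)/2}$. Hence $\|\partial_tu\|_\infty^{p-1}$ is integrable in time along a free wave if
\[
p>p_G(n):=1+\frac2{n-1}.
\]
The Glassey conjecture \cite{G} asserts that small data give global solutions if and only if $p>p_G(n)$. Blow-up for $p\leq p_G(n)$ was studied by John, Schaeffer, Rammaha and Agemi \cite{J,Sc,R,A}, and was proved in all dimensions by Zhou \cite{Z}. Global existence for $p>p_G(n)$ is due to Sideris \cite{Si} for radial data with $n=3$, and to Hidano and Tsutaya \cite{HT} and Tzvetkov \cite{T} for general data with $n=2,3$. In higher dimensions, Hidano, Wang and Yokoyama \cite{HWY} obtained global solutions for small \emph{radial} data in $H^2\times H^1$ when
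\begin{equation}\label{HWY}
1+\frac2{n-1}<p<1+\frac2{n-2}.
\end{equation}
The case of general data with $n\geq4$ has remained open (see \cite{DW} for a recent account). We give a negative answer for all $n\geq9$.

A heuristic for our result is suggested by the analysis of non-polynomial nonlinearities by Masaki and Miyazaki \cite{MM} and Kawamoto and Miyazaki \cite{KM} (see also \cite{MS}). They evaluate a homogeneous nonlinearity on a free wave and expand it in a Fourier series. The resonant coefficient determines the long-time behavior, and the non-resonant terms are removed by integration by parts.

Let us apply this heuristically to \eqref{NLW}. The Fourier coefficients of $|\cos(t-x_1)|^p$ decay only like $|k|^{-p-1}$, and every harmonic $e^{ik(t-x_1)}$ is resonant for $\Box$. Thus smooth data can generate plane waves of frequency $k$ whose amplitude is a power $k^{-s}$. A beam of unit width and frequency $k$ does not decay before the time $k$, whereas $z'=z^p$ blows up from the value $k^{-s}$ at a time of order $k^{s(p-1)}$. This suggests blow-up when $s(p-1)<1$, a condition that does not involve the dimension.

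Three earlier observations are related to this mechanism. Lindblad \cite{L} used concentration along a light ray to disprove local existence for rough data. Loss of regularity caused by non-smooth powers was proved for heat and Schr\"odinger equations in \cite{CDW,PT}. Keel and Tao \cite{KT} conjectured that, for Klein--Gordon equations, the exponent suggested by the linear decay is not critical in high dimensions.

In high dimensions, one cannot expect solutions to be smooth everywhere. We therefore exclude a class much larger than that of classical solutions.

\begin{Def}
A \emph{weak solution} on $[0,T)$ is a function $u(t)=\ep u_0+\int_0^tu_t\,dt'$ with $u_t\in L^p_{\rm loc}([0,T)\times\R^n)$ such that
\[
\iint u\,\Box\varphi=\iint F(u_t)\varphi+\ep\int\big(u_1\varphi(0)-u_0\varphi_t(0)\big)\,dx
\]
for all $\varphi\in C_0^2([0,T)\times\R^n)$. It is \emph{admissible} if it agrees with the classical solution in every backward cone $\{t\geq0,\ |x-x_*|\leq t_*-t\}$, $t_*<T$, in which \eqref{NLW} has a $C^2$ solution.
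\end{Def}

\begin{Rem}
By the local energy inequality and Gronwall's lemma, a weak solution is admissible if, locally, $\partial u\in L^\infty_tL^2_x$ and $|u_t|^{p-1}\in L^1_tL^\infty_x$. In particular, $C^1$ solutions are admissible. So is every weak solution, bounded or not, that is a distributional limit of the energy solutions of $\Box u=\min(|u_t|,k)^p$ as $k\to\infty$. Indeed, for large $k$ these coincide with the classical solution in any cone as above.
\end{Rem}

\subsection*{Notations}
We write $x=(x_1,y)\in\R\times\R^{n-1}$, $\J x=(1+|x|^2)^{1/2}$ and $\partial=(\partial_t,\nabla)$. We put
\[
m=\frac{n-1}2,\qquad \alpha=\frac1{p-1}.
\]
The symbol $Z^I$ denotes a product of $|I|$ of the fields $\partial_{x_k}$ and $x_k\partial_{x_l}-x_l\partial_{x_k}$. We fix a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. All space-time sets are subsets of $\{t\geq0\}$. The constants in $\lesssim$ and $\sim$ never depend on the small parameters $\mu$ and $\kappa$ introduced below.

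\subsection{Main results}
\begin{Assu}\label{A1}
There is an integer $j\geq2$ such that
\[
s:=jp+1<\frac1{p-1}<\frac{n-1}2<s_1:=j(2p-1)+2.
\]
\end{Assu}

The middle inequality means $p>p_G(n)$. The assumption implies
\begin{equation}\label{conseq}
p<\tfrac43,\qquad j(p-1)<1,\qquad j<m,\qquad j+1<s<j+2.
\end{equation}

\begin{Thm}\label{T1}
Under Assumption \ref{A1}, there exist $u_0,u_1\in C_0^\infty(\R^n)$ and $\ep_0>0$ with the following property. For every $\ep\in(0,\ep_0]$, the problem \eqref{NLW} has no admissible solution on $[0,\ep^{-2p/(\alpha-s)})$.
\end{Thm}

\begin{Cor}\label{C1}
Let $n\geq9$, and set
\[
p_9=\frac{1+\sqrt{17}}4,\qquad p_{11}=\frac{1+\sqrt7}3,\qquad p_n=1+\frac2{n-2}\quad(n\neq9,11).
\]
Then $p_n>p_G(n)$, and the conclusion of Theorem \ref{T1} holds whenever $p_G(n)<p<p_n$. In particular, the Glassey conjecture is false for every $n\geq9$.
\end{Cor}

\begin{Rem}
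For $n=10$ and $n\geq12$, the range in Corollary \ref{C1} is exactly \eqref{HWY}. In these dimensions, the radial symmetry in \cite{HWY} cannot be removed for any exponent in that range, even for $C_0^\infty$ data.
\end{Rem}

\begin{Rem}
We do not decide the cases $4\leq n\leq8$, and we do not claim that the range of $p$ or the bound on the existence time is optimal. Nor do we assert local existence on all of $\R^n$. For our data, a $C^2$ solution does exist for all time in the region $x_1>t$ (see Section \ref{sec:4}). The obstruction lies just behind this region.
\end{Rem}

\subsection{Strategy of the proof and setting}
After dividing $u$ by $\ep$, the problem becomes
\begin{equation}\label{eq}
\Box u=\mu F(u_t),\qquad (u,u_t)|_{t=0}=(u_0,u_1),\qquad \mu=\ep^{p-1}.
\end{equation}
For $r_0\in(0,1/10]$, let $\gamma(y)=\exp(-1/(|y|^2-r_0^2))$ if $|y|>r_0$, and $\gamma(y)=0$ otherwise. Then $|\nabla\gamma|\leq1$. On bounded sets, and uniformly in $r_0$,
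\begin{equation}\label{flat}
|\partial_y^\nu\gamma|\leq C_{\nu,\eta}\gamma^{1-\eta}\qquad(0<\eta<1).
\end{equation}
We use the null coordinates and their bent versions
\[
A=x_1-t,\qquad B=x_1+t,\qquad a=A+\gamma(y),\qquad b=B+\gamma(y).
\]
Near the disc $\Sigma=\{t=x_1=0,\ |y|\leq r_0\}$, our free solution $U$ will satisfy
\[
U_t\approx P(a,b):=a^j+cb^j.
\]
The function $F(P)$ is homogeneous in $(a,b)$. Its resonant part is its zero frequency along the rays $a=\text{const}$, namely the finite part of $\int_a^\infty F(P)\,db$. By homogeneity, this equals $g_\pm|a|^s$ for $\pm a>0$. The remaining, non-resonant part is removed by one integration in $b$, with a binomial expansion. This splitting resembles the one in \cite{MM,KM}.

We choose $c>0$ so that $g_+=0$. Then nothing resonant is emitted ahead of the plane $A=0$ to leading order, and the solution there is global. On the other hand, $g_->0$ by convexity. Behind the plane, this gives a positive wave of size $\mu|A|^s$, to which we apply a test function argument.

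To state the estimate for the non-resonant part, we need some weights. For a large $R$, let
\[
o_0=(-5,0,\dots,0),\quad R_0=10,\qquad o_\pm=(-5,\pm R,0,\dots,0),\quad R_\pm=R-2r_0,
\]
and put $q_i=t+R_i-|x-o_i|$ for $i\in\{0,+,-\}$. Define
\[
q=\min(1,\max_iq_i),\qquad \beta=\min(1,\,2t+|x_1|+\gamma(y)),
\]
and, where $q>0$,
\[
\ell=\beta q^2,\qquad \Lambda=\J t^{-m}\beta^jq^{2m}e^{-1/q}.
\]
The function $q$ measures the distance to the outer front of $U$, and $\beta$ vanishes exactly on $\Sigma$. For small $\theta,t_0>0$, let $\cS=\{b>0,\ A\geq-\theta b\}$ and
\[
\cG=\big\{q>0,\ \J x\geq t-3,\ \min_i|x-o_i|\geq1\big\}\setminus\big(\{t\leq t_0,\ |x|\leq3\}\setminus\cS\big).
\]
On $\cS$ we have $x_1\geq-\theta b$, and hence
\begin{equation}\label{sector}
b\sim t+|x_1|+\gamma,\qquad -\theta b\leq a\leq b.
\end{equation}
For a positive function $G$, we write $\phi=\cO(G)$ if
\[
|\partial_t^kZ^I\partial_y^\nu\phi|\leq C_{k,I,\nu,\eta}\,G\,\ell^{-k-|I|}(\beta^\eta q^2)^{-|\nu|}
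\]
for all $k,I,\nu$ and all $\eta>0$. Thus $y$-derivatives cost almost nothing near $\Sigma$. These bounds multiply under products. If $\phi=\cO(G)$ and $\phi\sim G$, then $\phi^r=\cO(G^r)$ for all real $r$.

\begin{Prop}\label{nonres}
One can choose $c,\theta,t_0,r_0,R$, with $t_0\leq1/4$, and functions $U$ and $\Xi$ independent of $\mu$, with the following properties. The function $U$ is a smooth solution of $\Box U=0$ for $x\notin\{o_0,o_\pm\}$, and it vanishes where $q\leq0$. The function $\Xi$ is smooth on $\cG$ and has zero Cauchy data. For small $\mu$, the sum $W=U+\mu\Xi$ satisfies
\begin{equation}\label{W}
W_t\sim\Lambda,\qquad W_t=\cO(\Lambda),\qquad \Enr:=F(W_t)-\Box\Xi=\cO(\Lambda^p\beta^{s_1-s})
\end{equation}
on $\cG$.
\end{Prop}

In Section \ref{sec:2}, we correct $W$ to an exact solution, using only \eqref{W}. Section \ref{sec:3} computes the resonant coefficients and proves Proposition \ref{nonres}. Section \ref{sec:4} treats the resonant term and proves the main results. An elementary lemma on spherical waves is proved in the Appendix.

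\section{Existence of solutions near the approximate solution}\label{sec:2}
Take $\zeta_1\in C_0^\infty(\R^{1+n})$ with $0\leq\zeta_1\leq1$ and $\zeta_1=1$ on $\{0\leq t\leq1,\ |x|\leq4\}$. Let $\kappa_0$ be a small dyadic number. For dyadic $\kappa\leq\kappa_0$, set
\[
\chi_\kappa=\chi(\J x-t+3)\prod_i\chi(|x-o_i|-1)\cdot\Big[1-\zeta_1+\zeta_1\,\chi\Big(\frac b\kappa\Big)\chi\Big(3+\frac{4A}{\theta b}\Big)\Big].
\]
Then $\chi_\kappa=\cO(1)$, and the part of its support in $\{q>0\}$ lies in $\cG$. For $\kappa<\kappa_0$, we have $b\sim\ell\sim\kappa$ on the support of $\chi_\kappa-\chi_{2\kappa}$. Moreover,
\begin{equation}\label{chi1}
\chi_\kappa=1\quad\text{if }A\geq-\theta\kappa/4\text{ and }b\geq2\kappa.
\end{equation}
On $[0,\infty)\times\R^n$, we solve
\begin{equation}\label{w}
\Box w=\mu\chi_\kappa\big(\Enr+\cN(w)\big),\qquad \cN(w)=F(W_t+w_t)-F(W_t),
\end{equation}
with zero Cauchy data. The right-hand side is understood to be zero where $q\leq0$.

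\begin{Prop}\label{exist}
Assume \eqref{W}, and let $M$ be a positive integer. If $\mu$ is small enough, then for every dyadic $\kappa\leq\kappa_0$ the problem \eqref{w} has a $C^2$ solution $w_\kappa$ that vanishes where $q\leq0$. For $|\nu|\leq M$, the function $\partial_y^\nu w_\kappa$ is $C^3$ where $q>0$, and
\begin{equation}\label{wbound}
|\partial_y^\nu\partial_tw_\kappa|+\kappa|\partial\partial_y^\nu\partial_tw_\kappa|\lesssim\mu\Lambda\qquad\text{if }q>0,\ \J x\geq t-3.
\end{equation}
\end{Prop}

Since $s_1>m$, we can fix $\sigma$ with $n/2<\sigma<s_1+1/2$. We also fix an integer $N>\sigma+5$ and $\lambda=(1+p)/2$. For $\bar x\in\R^n$, let
\[
\rho_{\bar x}=e^{\lambda/q}\min(1,\ \beta+t+|x-\bar x|)^{-j}.
\]
For $k\in\{0,N\}$ and functions that vanish where $q\leq0$, define
\[
\|\phi\|_{k,t}=\sup_{\bar x}\sum_{|\nu|\leq M}\sum_{|I|\leq k}\big\|\rho_{\bar x}\ell^{|I|-k}Z^I\partial_y^\nu\phi(t)\big\|_{L^2},\qquad
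\|w\|_{X_k}=\sup_{t>0}\|\partial w\|_{k,t}.
\]
The rotation fields give decay in time, as in \cite{K}. The supremum over $\bar x$ gives vanishing on $\Sigma$.

\begin{Lem}\label{lin}
(i) If $w$ has zero Cauchy data, then $\|w\|_{X_k}\lesssim\int_0^\infty\|\Box w\|_{k,t}\,dt$.

(ii) For $l\in\{0,1\}$, $|\nu|\leq M$ and $\vartheta=(l+n/2)/N$,
\[
|\nabla^l\partial_y^\nu\phi(t,x)|\lesssim\Lambda\,\|\phi\|_{0,t}^{1-\vartheta}\|\phi\|_{N,t}^{\vartheta}\qquad\text{if }q>0,\ \J x\geq t-3.
\]

(iii) Suppose that $|\partial_y^\nu w_t|$ and $|\partial_y^\nu w'_t|$ are at most $W_t/2$ on $\cG$ for $|\nu|\leq M$. Then
\begin{align}
\|\chi_\kappa\cN(w)\|_{N,t}&\lesssim\J t^{-m(p-1)}\|w_t\|_{N,t},\label{tame}\\
\sum_{|\nu|\leq M}\big|\partial_y^\nu\big(\chi_\kappa(\cN(w)-\cN(w'))\big)\big|&\lesssim\J t^{-m(p-1)}\sum_{|\nu|\leq M}|\partial_y^\nu(w_t-w'_t)|.\label{lip}
\end{align}
\end{Lem}

\begin{proof}
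(i) Each of the functions $q$, $\beta$ and $t+|x-\bar x|$ satisfies $\partial_t\phi\geq|\nabla\phi|$ almost everywhere. Let $\varpi=\min(\rho_{\bar x}\ell^{|I|-k},C)$, extended by $C$ to $q\leq0$. Then $\partial_t\varpi+|\nabla\varpi|\leq0$. For $f$ with zero data, the energy identity therefore gives
\[
\|\varpi\,\partial f(t)\|_2\leq\int_0^t\|\varpi\,\Box f\|_2\,dt'.
\]
The operator $Z^I\partial_y^\nu$ is spatial and commutes with $\Box$. We take $f=Z^I\partial_y^\nu w$ and let $C\to\infty$.

(ii) Give $\R^n$ the metric $dr^2+r^2\J r^{-2}g_{S^{n-1}}$, $r=|x|$, which is cylindrical at infinity. In its unit charts, the fields $Z$ have uniformly smooth coefficients and span the tangent space uniformly. Lebesgue measure is comparable to $\J x^{2m}$ times the Riemannian measure.

For fixed $t>0$, call a ball with center $x$ and radius $\delta\ell(t,x)$ a \emph{cell}, where $\delta>0$ is a small constant. The functions $q$, $\beta$ and $\min(1,\beta+t+|x-\bar x|)$ are uniformly Lipschitz on $\{q>0\}$ in this metric, since the last two equal $1$ for $t\geq1$. Hence $\ell$, $\Lambda$ and $\rho_{\bar x}$ vary by bounded factors on a cell.

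Apply the Gagliardo--Nirenberg inequality, rescaled to the cell centered at $x$, and choose $\bar x=x$. This gives (ii) with $\J x^{-m}e^{-\lambda/q}\beta^j$ in place of $\Lambda$. That quantity is $\lesssim\Lambda$ because $\lambda>1$.

(iii) Put $z_\nu=\partial_y^\nu w_t/W_t$ and ${\bf z}=(z_\nu)_{|\nu|\leq M}$. Then
\[
\cN(w)=W_t^p\big((1+z_0)^p-1\big),\qquad \partial_{y_k}z_\nu=z_{\nu+e_k}-z_\nu\,\partial_{y_k}W_t/W_t.
\]
By induction, $\partial_y^\nu(\chi_\kappa\cN(w))$ is a finite sum of terms $\phi\,H({\bf z})$. Here $H$ is smooth on $\{\max|z_\nu|\leq1/2\}$, $H(0)=0$, and $\phi=\cO(\Lambda^p(\beta^\eta q^2)^{-M})$ is independent of $w$. Taking $\eta M\leq j(p-1)$, we get $\phi=\cO(\J t^{-m(p-1)}\Lambda)$. This proves \eqref{lip}.

Next, cover the support of $\chi_\kappa(t)$ in $\{q>0\}$ by cells centered in this set, with bounded overlap. For small $\delta$, these cells lie in $\cG$. On each of them, the rescaled Moser inequality reads
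\[
\sum_{|I|\leq N}\ell^{|I|}\|Z^IH({\bf z})\|_2\lesssim\sum_{|I|\leq N}\ell^{|I|}\|Z^I{\bf z}\|_2.
\]
Since $1/W_t=\cO(1/\Lambda)$, we obtain \eqref{tame} by inserting the weights and summing the squares over the cells.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
We treat all $\kappa$ at once, in the spirit of Bona and Smith \cite{BS}. Put $\chi_{2\kappa_0}=0$ and $w_{2\kappa_0}=0$. For a family $w=(w_\kappa)$ with zero Cauchy data, define
\[
[w]=\sup_\kappa\big(\kappa^{N-\sigma}\|w_\kappa\|_{X_N}+\kappa^{-\sigma}\|w_\kappa-w_{2\kappa}\|_{X_0}\big).
\]
Apply Lemma \ref{lin} (ii) to each term of $w_\kappa=\sum_{\kappa'\geq\kappa}(w_{\kappa'}-w_{2\kappa'})$. Since $\sigma>n/2$, we find, for $l\in\{0,1\}$,
\begin{equation}\label{point}
\kappa^l|\nabla^l\partial_y^\nu\partial w_\kappa|\lesssim[w]\,\Lambda\sum_{\kappa\leq\kappa'\leq\kappa_0}\kappa^l(\kappa')^{\sigma-n/2-l}\lesssim[w]\,\Lambda.
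\end{equation}
Thus Lemma \ref{lin} (iii) applies when $[w]$ is small.

We claim that
\begin{equation}\label{source}
\int_0^\infty\|\chi_\kappa\Enr\|_{N,t}\,dt\lesssim\kappa^{\sigma-N},\qquad
\int_0^\infty\|(\chi_\kappa-\chi_{2\kappa})\Enr\|_{0,t}\,dt\lesssim\kappa^\sigma.
\end{equation}
The section of $\cG$ at time $t$ has volume $\lesssim\J t^{2m}$, and $\lambda<p$. So the part outside a fixed neighborhood of $\Sigma$ contributes $\lesssim\J t^{-m(p-1)}$ to the norms. This is integrable, and it enters the second integral only for $\kappa=\kappa_0$.

Near $\Sigma$, we have $q=1$ and $\ell\sim b\gtrsim t+\kappa$ on the support of $\chi_\kappa$. There $\Enr=\cO(b^{s_1-1})$. Choosing $\eta$ small, we get
\[
|Z^I\partial_y^\nu(\chi_\kappa\Enr)|\lesssim b^{\sigma-3/2-|I|}.
\]
Also $\rho_{\bar x}\lesssim1+|y-\bar y|^{-j}$, which is locally square integrable in $y$ because $j<m$. Integrating in the variables $(b,y)$, we bound this part of the first integrand by $C(t+\kappa)^{\sigma-1-N}$. For $\kappa<\kappa_0$, the second integrand is $\lesssim\kappa^{\sigma-1}$ and vanishes unless $t\lesssim\kappa$. This proves \eqref{source}.

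Let $(\Phi w)_\kappa$ be the solution with zero data and source $\mu\chi_\kappa(\Enr+\cN(w_\kappa))$. We write
\[
\chi_\kappa\cN(w_\kappa)-\chi_{2\kappa}\cN(w_{2\kappa})=\chi_\kappa\big(\cN(w_\kappa)-\cN(w_{2\kappa})\big)+(\chi_\kappa-\chi_{2\kappa})\cN(w_{2\kappa}).
\]
The last term is supported in $\ell\sim\kappa$. By \eqref{lip} with $w'=0$, its norm $\|\cdot\|_{0,t}$ is $\lesssim\J t^{-m(p-1)}\kappa^N\|w_{2\kappa}\|_{X_N}$. Lemma \ref{lin} and \eqref{source} now give
\[
[\Phi w]\leq C\mu(1+[w]),\qquad \|(\Phi w-\Phi w')_\kappa\|_{X_0}\leq C\mu\|w_\kappa-w'_\kappa\|_{X_0}.
\]
The set $\{[w]\leq2C\mu\}$ is complete for the distance $\sup_\kappa\|w_\kappa-w_\kappa'\|_{X_0}$, by weak lower semicontinuity. For small $\mu$, the map $\Phi$ is a contraction on it.

The regularity of the fixed point follows from $N>n/2+5$ and the equation. Finally, \eqref{wbound} follows from \eqref{point}. For the second time derivative, we use $\partial_t^2=\Delta+\Box$ and $|\partial_y^\nu\Box w_\kappa|\lesssim\mu\Lambda$.
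\end{proof}

\section{Preliminary estimates}\label{sec:3}
\subsection{The resonant coefficients}
For $a\in\R$ and $b\geq0$, let
\[
D(a,b)=|a^j+cb^j|^p-(cb^j)^p-p(cb^j)^{p-1}a^j.
\]
By strict convexity, $D>0$ for $a\neq0$. As $b\to\infty$, the function $D$ and its $a$-derivatives are $O(b^{-j(2-p)})$, locally uniformly in $a$. Since $j(2-p)>1$, we may define
\[
Q(a,b)=-\frac{c^pb^{jp+1}}{jp+1}-\frac{pc^{p-1}a^jb^{j(p-1)+1}}{j(p-1)+1}+\int_b^\infty D(a,b')\,db'\qquad(b\geq0).
\]
For $b<0$, put $Q(a,b)=Q(a,0)+\int_b^0|P(a,b')|^p\,db'$. Then $Q$ is positively homogeneous of degree $s$, and
\begin{equation}\label{Q}
\partial_bQ=-|P|^p.
\end{equation}
The resonant coefficients are $g_+=Q(1,1)$ and $g_-=Q(-1,-1)$.

\begin{Lem}\label{tune}
There is $c>0$ such that $g_+=0$ and $g_->0$.
\end{Lem}
\begin{proof}
For every $c$, we have $g_-\geq Q(-1,0)=\int_0^\infty D(-1,b)\,db>0$. By scaling, $Q(1,0)=C_1c^{-1/j}$, where $C_1>0$ does not depend on $c$. Hence \eqref{Q} gives
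\[
g_+=C_1c^{-1/j}-\int_0^1(1+cb^j)^p\,db.
\]
This decreases continuously from $+\infty$ to $-\infty$ as $c$ runs over $(0,\infty)$.
\end{proof}

We fix this $c$, and we fix $\theta\in(0,1/2]$ with $\theta^j\leq c/2$. In the sector $\{b>0,\ -\theta b\leq a\leq b\}$, we have $P\sim b^j$, so $Q$ is smooth there. In this sector, set
\[
\Psi(a,b)=\frac14\int_b^aQ(a',b)\,da'.
\]
This function is smooth and homogeneous of degree $s+1$, and
\begin{equation}\label{Psi}
4\partial_a\Psi=Q,\qquad -4\partial_a\partial_b\Psi=P^p.
\end{equation}
Since $g_+=0$, both $\Psi$ and its gradient vanish on $a=b$, that is, at $t=0$.

\subsection{The free solution}
The following spherical waves are constructed in the Appendix.

\begin{Lem}\label{sph}
For $i\in\{0,+,-\}$, there is a smooth solution $Y_i$ of $\Box Y_i=0$ in $\{x\neq o_i\}$, depending only on $o_i$ and $R_i$. It vanishes for $q_i\leq0$, and $\partial_tY_i>0$ for $q_i>0$. With $G=\J t^{-m}q^{2m}e^{-1/q}$, we have $\partial_tY_i=\cO(G)$ and $\sum_i\partial_tY_i\sim G$ on $\cG$.
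\end{Lem}

\begin{Lem}\label{free}
One can choose $t_0,r_0,R$ and a smooth solution $U$ of $\Box U=0$ for $x\notin\{o_0,o_\pm\}$, vanishing where $q\leq0$, such that $U_t\sim\Lambda$ and $U_t=\cO(\Lambda)$ on $\cG$. Moreover,
\begin{equation}\label{UP}
U_t-P(a,b)=\cO(\beta^s)\quad\text{in a full neighborhood of $\Sigma$ in $\{t\geq0\}$}.
\end{equation}
\end{Lem}
\begin{proof}
For each fixed $y$, the function $\Pi=(cb^{j+1}-a^{j+1})/(j+1)$ solves the one-dimensional wave equation, and $\partial_t\Pi=P$. Let $U'$ be the free solution with data
\[
(1-\chi(|x|))\,(\Pi-Y_0,\ \partial_t\Pi-\partial_tY_0)|_{t=0},
\]
and let $U^\flat=Y_0+U'$. Until $r_0$ is fixed below, all estimates are uniform in $r_0$.

In $|x|\leq1$, the data $(f_0,f_1)$ of $U^\flat$ are constant multiples of $(x_1+\gamma)^{j+1}$ and $(x_1+\gamma)^j$. Taylor's formula in $t$ gives
\[
U^\flat=\sum_{k\leq j+1}\Big(\frac{t^{2k}}{(2k)!}\Delta^kf_0+\frac{t^{2k+1}}{(2k+1)!}\Delta^kf_1\Big)+t^{2j+4}\cdot(\text{smooth}).
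\]
Assign degree one to each of $t$, $x_1$ and $\partial_y^\nu\gamma$, $|\nu|\geq0$. Then $\partial_{x_1}^2$ lowers the degree by two, and $\Delta_y$ preserves it. The terms containing no $\Delta_y$ add up to $\Pi$, and all other terms have degree at least $j+3$. By \eqref{flat}, we have $t,x_1,\gamma=\cO(\beta)$ and $\partial_y^\nu\gamma=\cO(\beta^{1-\eta})$ for every $\eta>0$. Since $s<j+2$, it follows that $U^\flat_t-P=\cO(\beta^s)$ in $|x|+t\leq1$.

By \eqref{sector} and $s>j$, there is $b_0>0$ such that $U_t^\flat\sim b^j$ in $\cS\cap\{b\leq b_0\}$. Next, $U_t^\flat(0,x)$ is a convex combination of $(1+c)(x_1+\gamma)^j$ and $\partial_tY_0(0,x)$. It therefore has a positive lower bound on $\{|x|\leq3,\ x_1+\gamma\geq b_0/2\}$. By continuity, there is $t_0\leq\min(1/4,b_0/2)$ such that
\begin{equation}\label{short}
U_t^\flat\sim\beta^j\quad\text{on }\cS\cap\{t\leq t_0,\ |x|\leq3\}.
\end{equation}

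Now fix $r_0=t_0/4$. For $|x|\leq3$, we have $\max_\pm q_\pm=t+|y_1|-2r_0+O(1/R)$. Choose $R$ so large that $\max_\pm q_\pm<0$ on $\Sigma$, and $\max_\pm q_\pm\geq r_0$ on $\{t=t_0,\ |x|\leq3\}$. The functions $q_\pm$ do not decrease along future-directed causal curves. Hence $\max_\pm q_\pm\geq r_0$ on $\{t\geq t_0,\ |x|\leq t+2\}$. This set contains the support of $U'$ for $t\geq t_0$.

Since the data of $U'$ belong to $C_0^\infty$, we have $|\partial_t^kZ^IU'_t|\lesssim\J t^{-m}$. Put
\[
U=U^\flat+C_0(Y_++Y_-)
\]
with a large constant $C_0$. By Lemma \ref{sph}, $U_t\sim\Lambda$ on $\cG\cap\{t\geq t_0\}$. For $t\leq t_0$ and $|x|>3$, the same holds because $U'=0$. For $t\leq t_0$ and $|x|\leq3$, it follows from \eqref{short}, since $\partial_tY_\pm\geq0$ and $Y_\pm=0$ near $\Sigma$. The latter fact also gives \eqref{UP}. The bound $U_t=\cO(\Lambda)$ follows from \eqref{UP} near $\Sigma$, and from Lemma \ref{sph} and the decay of $U'$ elsewhere.
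\end{proof}

\subsection{Estimates for the non-resonant term}
\begin{proof}[Proof of Proposition \ref{nonres}]
Take $b_1>0$ so small that the closure of $\cS\cap\{b\leq2b_1\}$ lies in $\{t<t_0,\ |x|<1\}$ and in the neighborhood where \eqref{UP} holds. Define
\[
\Xi=(1-\chi(b/b_1))\Psi(a,b)\quad\text{on }\cS,\qquad \Xi=0\quad\text{on }\cG\setminus\cS.
\]
Then $\Xi$ is smooth on $\cG$ and has zero Cauchy data. By homogeneity and \eqref{sector}, $\Xi_t=\cO(\beta^s)$. With Lemma \ref{free}, this gives the first two claims of \eqref{W} for small $\mu$. It also gives the third claim outside $\cS\cap\{b\leq b_1\}$.

In $\cS\cap\{b\leq b_1\}$, we have $W_t=P+\cO(\beta^s)$ and $W_t\sim P\sim\beta^j$. Hence
\[
F(W_t)=P^p+\cO(\beta^{j(p-1)+s}).
\]
For any function $\phi$ of $(a,b)$,
\begin{equation}\label{box}
\Box\phi=-4\partial_a\partial_b\phi-|\nabla\gamma|^2(\partial_a+\partial_b)^2\phi-(\Delta\gamma)(\partial_a+\partial_b)\phi.
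\end{equation}
By \eqref{flat} and \eqref{Psi}, we get $\Box\Xi=P^p+\cO(\beta^{s+1-\eta})$ for every $\eta>0$. Since $j(p-1)<1$, we conclude that $\Enr=\cO(\beta^{j(p-1)+s})$. The exponent equals $s_1-1=jp+s_1-s$, as required.
\end{proof}

\section{Estimates for the resonant term}\label{sec:4}
The data in Theorem \ref{T1} are
\[
(u_0,u_1)=\chi(x_1+3)\,(U,U_t)|_{t=0}\in C_0^\infty(\R^n)^2.
\]
Fix integers $L\geq\alpha+1$ and $K>1+(s+1)(2\alpha+2)/(\alpha-s)$. Let $w_\kappa$ be given by Proposition \ref{exist} with $M=2K+2$. On $\cH=\{A\geq-\theta\kappa/4\}$, define
\[
v=U+\mu\chi(b/\kappa)\Xi+w_\kappa.
\]
This is a $C^2$ function with Cauchy data $(u_0,u_1)$. By \eqref{chi1} and \eqref{w}, it solves \eqref{eq} outside the zone $\cZ=\cH\cap\{b\leq2\kappa\}$. In particular, it does so in $\{A>2\kappa\}$. Letting $\kappa\to0$, and using uniqueness in backward cones, we obtain a global $C^2$ solution in $\{x_1>t\}$.

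From now on, we tie the dyadic number $\kappa$ to $\mu$ by
\begin{equation}\label{param}
\kappa^{\alpha-s}\sim\mu^{2\alpha+2},\qquad T=\mu/\kappa.
\end{equation}
Then $T\to\infty$ as $\mu\to0$. We work in the tube
\[
\cT=\cH\cap\{A\leq3\kappa,\ |y|\leq1,\ B\leq T\},\qquad |\cT|\lesssim\kappa T,
\]
and we put $\omega=A/\kappa+\theta/4\geq0$.

Since $b=A+\gamma+2t$, we have $t+|x_1|+\gamma\lesssim\kappa$ on $\cZ$. Therefore $|\cZ|\lesssim\kappa^2$, and $|y|\leq1/4$ on $\cZ$. By \eqref{UP} and \eqref{wbound},
\begin{equation}\label{vP}
v_t=P+o(\kappa^j)\quad\text{uniformly on $\cZ$ as $\mu\to0$}.
\end{equation}

\subsection{Lower bound for $\Er$}
For a small constant $\delta_0>0$, define on $\cT$
\[
\chi_0=\chi\big(|P|/(\delta_0\kappa^j)\big),\qquad V=\mu\chi_0F'(v_t),\qquad \Er=\mu\chi_0F(v_t)-\Box v.
\]
If $\delta_0\leq c/4$, then $\chi_0=1$ for $b\geq\kappa$. Thus $\Er$ is supported in $\cZ$.

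\begin{Lem}\label{lower}
One can fix $\delta_0$ so that, for small $\mu$,
\[
|\Er|\lesssim\mu\kappa^{s-1},\qquad \iint_{\cT}\Er\,\omega^L\gtrsim\mu\kappa^{s+1}.
\]
\end{Lem}
\begin{proof}
Recall that $jp=s-1$. On $\cZ$, the estimates \eqref{W} and \eqref{wbound} give $\Box w_\kappa=o(\mu\kappa^{s-1})$. Together with \eqref{Psi}, \eqref{box} and \eqref{vP}, this yields
\[
\mu^{-1}\Er=\big\{|P|^p+\partial_b(\chi(b/\kappa)Q)\big\}-(1-\chi_0)|P|^p+o(\kappa^{s-1}).
\]
The upper bound follows.

For fixed $(a,y)$, the factor $\omega$ is constant and $b$ runs over $b\geq a$. By \eqref{Q}, the expression in braces equals $\partial_b((\chi(b/\kappa)-1)Q)$, which vanishes for $b\geq2\kappa$. By Lemma \ref{tune}, its integral in $b$ is
\[
(1-\chi(a/\kappa))\,Q(a,a)=g_-\max(-a,0)^s\geq0.
\]
We have $a=A$ for $|y|\leq r_0$. Integrating in $(a,y)$ against $\omega^L$, we therefore get at least $c_1\kappa^{s+1}$, where $c_1>0$ does not depend on $\delta_0$. The other two terms contribute at most $(C\delta_0^p+o(1))\kappa^{s+1}$ in absolute value. It remains to take $\delta_0$ small.
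\end{proof}

\subsection{Construction of a test function}
A plane wave is the test function behind the arguments of Rammaha \cite{R} and Zhou \cite{Z}. Here the resonant wave is at first much smaller than $v$. We must therefore correct the plane wave so that it solves the adjoint linearized equation to high order.

\begin{Lem}\label{test}
There are functions $\psi$ and $\psi_K$ on $\cT$, which are $C^2$ after extension by zero to $\omega<0$, such that
\[
\Box\psi+\partial_t(V\psi)=\partial_t(V\psi_K)-\Delta_y\psi_K
\]
and
\[
|\psi-\omega^L|\lesssim\mu\omega^L,\qquad \kappa|\partial_A\psi|\lesssim\omega^{L-1},\qquad |\psi_K|+|\Delta_y\psi_K|\lesssim\mu^K\omega^L.
\]
\end{Lem}
\begin{proof}
We first show that, on $\cT$,
\begin{equation}\label{V}
|(\kappa\partial)^l\partial_y^\nu V|\lesssim\mu\J t^{-m(p-1)}\qquad(l\leq1,\ |\nu|\leq M).
\end{equation}
Note that $q=1$ on $\cT$. For $b\geq\kappa$, Lemma \ref{free}, the bounds for $\Xi$ and \eqref{wbound} give $v_t\sim\Lambda$ and $|(\kappa\partial)^l\partial_y^\nu v_t|\lesssim\Lambda\beta^{-\eta|\nu|}$. For $b\leq\kappa$, the same derivatives of $v_t$ and of $P$ are $\lesssim\kappa^{j-\eta|\nu|}$, and $|v_t|\sim\kappa^j$ on the support of $\chi_0$ by \eqref{vP}. In both cases, the chain rule gives \eqref{V} once $\eta M\leq j(p-1)$.

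In the coordinates $(A,B,y)$, we have $\Box=-4\partial_A\partial_B-\Delta_y$ and $\partial_t=\partial_B-\partial_A$. Let
\[
I_A\phi=\int_{-\theta\kappa/4}^A\phi\,dA',\qquad I_B\phi=-\int_B^T\phi\,dB'.
\]
Both paths of integration stay in $\cT$. Starting from $\psi_0=\omega^L$, define
\[
4\psi_{k+1}=I_A(V\psi_k)-I_B(V\psi_k)-I_BI_A\Delta_y\psi_k.
\]
Then $4\partial_A\partial_B\psi_{k+1}=\partial_t(V\psi_k)-\Delta_y\psi_k$. So $\psi=\sum_{k=0}^K\psi_k$ satisfies the stated equation.

The function $\omega$ increases with $A$, the right-hand side of \eqref{V} has integral $O(\mu)$ in $B$, and $\kappa T=\mu$. Induction on $k$ thus gives
\[
|(\kappa\partial_A)^l\partial_y^\nu\psi_k|\lesssim\mu^k\omega^{L-l}\qquad(l\leq1,\ |\nu|\leq M-2k),
\]
which proves the estimates. Finally, each $\partial_y^\nu V$ is $C^2$. Hence all derivatives of $\psi_k$ of order at most two are $O(\omega^{L-2})$, with constants depending on $\kappa$. Since $L>4$, the extension by zero is $C^2$.
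\end{proof}

\subsection{Proof of main results}
\begin{proof}[Proof of Theorem \ref{T1}]
Since $\mu^{2\alpha+2}=\ep^{2p}$, we have $T\leq\ep^{-2p/(\alpha-s)}$ for small $\ep$. It is therefore enough to exclude an admissible solution $u$ of \eqref{eq} on $[0,T)$. Suppose that there is one, and put $h=u-v$ on $\cT$.

We first show that $h=0$ if $A>2\kappa$ or $|y|>1/2$. The backward cone from a point $(A,B,y)\in\cT$ lies in $\cH$. If it contains a point $(A',B',y')\in\cZ$, then
\[
A\leq A'\leq2\kappa,\qquad |y-y'|^2\leq(A'-A)(B-B')\lesssim\kappa T=\mu,
\]
so $|y|\leq1/2$. If it does not meet $\cZ$, then $v$ is a classical solution in the cone, and $u=v$ there by admissibility.

The equation for $h$ is
\[
\Box h-Vh_t=\Er+\mu\cP,\qquad \cP=F(u_t)-\chi_0\big(F(v_t)+F'(v_t)h_t\big).
\]
Convexity gives $\cP\geq0$. Young's inequality gives $|h_t|^p\lesssim\cP+|v_t|^p$, and hence
\begin{equation}\label{ht}
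|h_t|\lesssim\cP^{1/p}+\J t^{-m}.
\end{equation}

Let $\zeta=1-\chi(2B/T)$, $\Theta=(\omega\zeta)^L$ and $\varphi=\zeta^L\psi$. For small $\mu$, we have $\varphi\geq\Theta/2$. We multiply $\varphi$ by cutoffs in $A$ and $y$ that equal one on $\{A\leq2\kappa,\ |y|\leq1/2\}$, and obtain a test function supported in $\cT$. These cutoffs do not affect the integrals below, all of which are taken over $\cT$. Since $h$ has zero Cauchy data,
\begin{equation}\label{id}
\iint(\Er+\mu\cP)\varphi=\iint h\big(\Box\varphi+\partial_t(V\varphi)\big).
\end{equation}
By Lemma \ref{test},
\[
\Box\varphi+\partial_t(V\varphi)=\partial_t(\zeta^LV\psi_K)-\zeta^L\Delta_y\psi_K+\partial_B(\zeta^L)\big(-4\partial_A\psi+V\psi-V\psi_K\big).
\]
After one integration by parts, the right-hand side of \eqref{id} is therefore at most
\[
C\mu^K\iint(|h_t|+|h|)\Theta+\frac C{\kappa T}\iint_{B\geq T/2}|h|\,\Theta^{1-1/L}.
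\]
For fixed $x$, the section of $\cT$ is a time interval of length at most $4\kappa$. The function $h$ vanishes at its initial point, and $\Theta$ does not increase along it. We may thus replace $|h|$ by $C\kappa|h_t|$, provided that we enlarge $B\geq T/2$ to $B\geq T/4$. Also $\Theta^{1-1/L}\lesssim\Theta^{1/p}$, because $L\geq\alpha+1=p/(p-1)$.

On the left-hand side of \eqref{id}, we use Lemma \ref{lower} and $\varphi=\omega^L(1+O(\mu))$ on $\cZ$. We arrive at
\[
\mu\kappa^{s+1}+\mu\iint\cP\Theta\lesssim\mu^K\iint|h_t|\Theta+\frac1T\iint_{B\geq T/4}|h_t|\Theta^{1/p}.
\]
Insert \eqref{ht}. In the first integral, use $\cP^{1/p}\leq1+\cP$. In the second, use
\[
T^{-1}(\cP\Theta)^{1/p}\leq\delta\mu\cP\Theta+C_\delta\,\mu^{-\alpha}T^{-\alpha-1}
\]
with $\delta$ small. The terms containing $\cP$ are then absorbed on the left. Since $|\cT|\lesssim\kappa T$, we obtain
\[
\mu\kappa^s\lesssim\mu^KT+(\mu T)^{-\alpha}+T^{-m}.
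\]
By \eqref{param}, $(\mu T)^{-\alpha}=\mu^{-2\alpha}\kappa^\alpha\sim\mu^2\kappa^s$. The last term is smaller, because $m>\alpha$. The choice of $K$ gives $\mu^KT\lesssim\mu^2\kappa^s$. Thus $1\lesssim\mu$, which is false for small $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We check Assumption \ref{A1}. Its middle inequality is $p>p_G(n)$. Note that $s=j+1+j/\alpha$ and $s_1=j+2+2j/\alpha$.

For $n=9$ take $j=2$, and for $n=11$ take $j=3$. Then $m=j+2<s_1$. The condition $s<\alpha$ reads $2p^2-p-2<0$ and $3p^2-2p-2<0$, respectively, that is, $p<p_n$. Also $p_9>5/4$ and $p_{11}>6/5$.

In the other dimensions, take $j=\lfloor n/2\rfloor-3\geq2$. By \eqref{HWY}, $\alpha>(n-2)/2\geq j+2$, so $s<j+2<\alpha$. Moreover, $s_1>j+2+2j/m$. For even $n$, we have $m=j+5/2$ and $2j/m>1/2$. For odd $n\geq13$, we have $m=j+3$ and $2j/m\geq1$. In both cases $s_1>m$.
\end{proof}

\section*{Appendix}
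\begin{proof}[Proof of Lemma \ref{sph}]
Let $\phi(\tau)=\int_0^\tau e^{-1/\tau'}d\tau'$ for $\tau>0$, and $\phi(\tau)=0$ otherwise. With $r=|x-o_i|$, put
\[
Y_i=\int_0^\infty\phi(t+R_i-r\cosh\vartheta)\sinh^{n-2}\vartheta\,d\vartheta.
\]
Differentiating under the integral sign, we find
\[
\Box Y_i=\frac1r\int_0^\infty\partial_\vartheta\big(\phi'(t+R_i-r\cosh\vartheta)\sinh^{n-1}\vartheta\big)\,d\vartheta=0.
\]
The substitution $\tau=r(\cosh\vartheta-1)$ gives
\[
\partial_tY_i=r^{-m}\int_0^\infty\phi'(q_i-\tau)\,\tau^{m-1}(2+\tau/r)^{m-1}\,d\tau.
\]
On $\cG\cap\{q_i>0\}$, we have $r\sim\J t$ and $q_i\lesssim1$, and $Z^Ir$ is bounded for $|I|\geq1$. For $z>0$ in a bounded set, $|\phi^{(k+1)}(z)|\lesssim z^{-2k}e^{-1/z}$ and
\[
\int_0^z(z-\tau)^{-2k}e^{-1/(z-\tau)}\tau^{m-1}\,d\tau\sim z^{2m-2k}e^{-1/z}.
\]
Indeed, for $\tau\leq z/2$, the quantity $1/(z-\tau)-1/z$ lies between $\tau/z^2$ and $2\tau/z^2$, and the part $\tau\geq z/2$ contributes $O(e^{-3/(2z)})$. Consequently,
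\[
\partial_tY_i\sim\J t^{-m}q_i^{2m}e^{-1/q_i},\qquad
|\partial_t^kZ^I\partial_tY_i|\lesssim\J t^{-m}q_i^{2m-2k-2|I|}e^{-1/q_i}.
\]
On bounded intervals, $z^{2m-2k}e^{-1/z}$ is increasing up to a constant factor. So $q_i$ may be replaced by $q$ in the upper bounds. The lower bound for the sum comes from the index with the largest $q_i$.
\end{proof}

\end{document}
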